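# Steered random walks cover graphs in linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the ε-steered random walk, a controller chooses each step with probability ε, and otherwise the step is uniformly random. We prove that the controller can cover any connected graph in expected time $O_\varepsilon(|E|)$. In particular, bounded-degree graphs are covered in linear time, which answers a question of Olesker-Taylor, Sauerwald and Sylvester. We also show that the worst-case cover time on $n$ vertices is $n^{2-\alpha(\varepsilon)+o(1)}$ for an explicit $\alpha(\varepsilon)>\varepsilon$, proving a conjecture of Bukh and Dubroff in sharp form. The same exponent governs how far the controller can raise a stationary probability. This proves the amended form of a conjecture of Azar, Broder, Karlin, Linial and Phillips.

## 1. Introduction

All graphs $G=(V,E)$ are finite, simple and connected, with $n\ge2$ vertices. Fix $0<\varepsilon<1$. A random walk on $G$ is *ε-steered* (or *ε-time-biased*) if, given the past, it moves from its current vertex $x$ to each neighbour with probability at least $(1-\varepsilon)/\deg x$. The remaining probability ε is distributed by a controller who knows the graph and the history. We allow the controller private randomness, since averaging over it preserves the defining inequality.

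Let $T(G,\varepsilon)$ be the least possible expected time to visit every vertex, from the worst starting vertex.

### Previous results

Azar, Broder, Karlin, Linial and Phillips [2] introduced the model with time-independent strategies. Cover times for this walk and the related choice random walk were studied in [4, 5, 6].

Olesker-Taylor, Sauerwald and Sylvester [9] proved that $T(G,\varepsilon)=O(n)$ for bounded-degree regular expanders. They asked whether this holds for every bounded-degree graph [9, Open Problem 2]. Bukh and Dubroff [3] proved it for graphs of uniform polynomial growth, and obtained $\varepsilon^{-1}\Delta n^{1+o(1)}$ for all graphs of maximum degree $\Delta$. Tung and Ueltzen [10] improved the latter to
$$T(G,\varepsilon)=O(\varepsilon^{-1}\Delta\, n\log^3 n),$$
the best previous general bound. Bukh and Dubroff also constructed graphs with $T(G,\varepsilon)=\Omega(n^{2-100\varepsilon})$, and conjectured an upper bound $n^{2-c\varepsilon}$ for some absolute $c>0$.

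Let $\pi$ be the stationary distribution of simple random walk. Azar et al. conjectured that a controller can raise the stationary probability of any vertex $v$ to $\pi(v)^{1-\varepsilon}$. Haslegrave, Sauerwald and Sylvester [6] observed that this fails when $\pi(v)$ is large. They amended the conjecture to $\pi(v)^{1-\varepsilon+o(1)}$ as $\pi(v)\to0$, and proved it when the mixing time is $\pi(v)^{-o(1)}$.

### New results

Define
$$\alpha(\varepsilon)=\inf_{b>1}\ \frac{1}{\ln b}\,\ln\frac{1+\varepsilon b}{1-\varepsilon}.$$
The expression exceeds ε for every $b$, because $b^\varepsilon\le1+\varepsilon b$. It tends to $\infty$ as $b\to1$ and to $1$ as $b\to\infty$. Hence $\varepsilon<\alpha(\varepsilon)\le1$. For example, $\alpha(1/4)=2/3$, and $\alpha(\varepsilon)=1$ for $\varepsilon\ge1/2$. As $\varepsilon\to0$, the ratio $\alpha(\varepsilon)/\varepsilon$ tends to $\min_{b>1}(b+1)/\ln b=3.591\ldots$

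**Theorem 1.** For $0<a<\alpha(\varepsilon)$ there is $C=C(\varepsilon,a)$ such that every graph with $n$ vertices and average degree $d$ satisfies
$$T(G,\varepsilon)\le C\,n\,d^{\,1-a}.$$
Moreover, $T(G,\varepsilon)=O(\varepsilon^{-56}|E|)$ with an absolute implied constant.

Thus $T(G,\varepsilon)=\Theta(n)$ whenever the average degree is bounded. We have not optimized the power of ε.

In the *choice random walk*, the controller picks one of two independently sampled uniform neighbours. This walk can emulate any $(1/\Delta)$-steered walk [4, Proposition 1]. So it too covers every bounded-degree graph in linear time.

The exponent in Theorem 1 is optimal.

**Theorem 2.** For $a>\alpha(\varepsilon)$ there is $c=c(\varepsilon,a)>0$ such that, for all $n\ge\Delta\ge2$, some $n$-vertex graph of maximum degree at most $\Delta$ has $T(G,\varepsilon)\ge c\,n\Delta^{1-a}$. Together with Theorem 1, this gives
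$$\max_{|V(G)|=n}T(G,\varepsilon)=n^{2-\alpha(\varepsilon)+o(1)}.$$

**Theorem 3.** For $0<a<\alpha(\varepsilon)$ there is $c=c(\varepsilon,a)>0$ with the following property. For every graph and every nonempty $S\subseteq V$, some time-independent, reversible ε-steered walk has stationary distribution $\pi'$ with
$$\pi'(S)\ge c\,\pi(S)^{1-a}.$$
For $\alpha(\varepsilon)<a<1$, no such bound holds for time-independent strategies, even when $|S|=1$.

Since $\alpha(\varepsilon)>\varepsilon$, the inequality conjectured by Azar et al. holds whenever $\pi(v)$ is small enough in terms of ε. This proves the amended conjecture.

### Outline

The proof of Theorem 1 is an induction over scales, with two mechanisms at each scale.

Where balls are large, every vertex is close to a sparse set of landmarks. We join these to the starting vertex by paths of large conductance. An $L^p$ inequality (§2) shows that such a sparse network is cheap to maintain.

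Where balls are small, we cut the graph into cells (§4) and cover each recursively, giving up if the walk strays too far. Bringing a stray walk back could cost a power of $n$. Instead, we cancel the displacements *on average* by adding a small flow to the surrounding Markov chain (§3). Scale $j$ then loses only a factor $1+O(2^{-j})$.

Several ingredients come from earlier work. Reweighting towards a shrinking set of targets is used in [9], and splicing tours along a tree of clusters is used in [3]. Our cells use the exponential shifts of [7, 8], which were brought to this problem in [10]. The majorant in Lemma 4 is in the spirit of Rubio de Francia's iteration in harmonic analysis.

## 2. An $L^p$ inequality

Fix $0<a<\alpha(\varepsilon)$ and put $p=1/a>1$. Define
$$\sigma=(1-\varepsilon)\sup_{b\ge1}\frac{b+b^a}{b+1},\qquad \lambda=\Big(\frac2{1+\sigma}\Big)^{1/2}.$$
For every $b\ge1$ we have $(1-\varepsilon)b^a<1+\varepsilon b$, that is, $(1-\varepsilon)(b+b^a)<b+1$. The ratio in the supremum tends to $1$ as $b\to\infty$. Therefore $\sigma<1$, and
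$$1-\sigma\lambda^2\ge\frac{1-\sigma}2,\qquad \ln\lambda\ge\frac{1-\sigma}4.$$

For $u:V\to[0,\infty)$, write $\|u\|=(\sum_x\deg(x)u(x)^p)^{1/p}$ and
$$\mathcal Mu(x)=\frac{1-\varepsilon}{\deg x}\sum_{y\sim x}\max\{u(x),u(y)\}.$$

**Lemma 4.** Let $g\ge0$ be supported on a nonempty set $A\subseteq V$. There is $u\ge0$ with $u=\mathcal Mu+g$ and
$$\sum_x\deg(x)\,u(x)\,\lambda^{\operatorname{dist}(x,A)}\le\frac{2\|g\|}{1-\sigma}\Big(\sum_x\deg(x)\,\lambda^{-\operatorname{dist}(x,A)}\Big)^{1-a}.$$

*Proof.* The map $u\mapsto\mathcal Mu+g$ is a contraction of the nonnegative functions in the supremum norm, so it has a fixed point $u$.

For every $v\ge0$,
$$\sum_x\deg(x)\,v(x)^{p-1}\mathcal Mv(x)\le\sigma\|v\|^p.\tag{1}$$
Indeed, an edge whose endpoints have values $s\ge t$ contributes $(1-\varepsilon)(s^p+st^{p-1})$ to the left side. This is at most $\sigma(s^p+t^p)$: take $b=(s/t)^p$ if $t>0$, and use $\sigma\ge1-\varepsilon$ if $t=0$.

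Now let $v(x)=\lambda^{2\operatorname{dist}(x,A)}u(x)$. Then $v\le\lambda^2\mathcal Mv+g$. Multiply by $\deg(x)v(x)^{p-1}$ and sum over $x$. By (1) and Hölder's inequality,
$$\|v\|^p\le\sigma\lambda^2\|v\|^p+\|g\|\,\|v\|^{p-1}.$$
Hence $\|v\|\le2\|g\|/(1-\sigma)$. The sum to be bounded equals $\sum_x\deg(x)v(x)\lambda^{-\operatorname{dist}(x,A)}$. A second application of Hölder's inequality, with $\lambda^{-1/(1-a)}\le\lambda^{-1}$, finishes the proof. ∎

*Proof of the first part of Theorem 3.* Apply Lemma 4 with $g=\mathbf 1_S$ and $A=V$. Then $u\ge1$ on $S$, and $u>0$ everywhere by connectivity. Give the edge $xy$ conductance $(1-\varepsilon)\max\{u(x),u(y)\}$.

The total conductance at $x$ is $\deg(x)\mathcal Mu(x)$, which lies between $(1-\varepsilon)\deg(x)u(x)$ and $\deg(x)u(x)$. The associated reversible walk is therefore ε-steered, and
$$\pi'(S)\ge\frac{(1-\varepsilon)\sum_{x\in S}\deg x}{\sum_x\deg(x)u(x)}\ge\frac{(1-\varepsilon)(1-\sigma)}2\,\pi(S)^{1-a}.\qquad∎$$

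### Carriers

Fix a parameter $D\ge1$. Eventually it will be the average degree of the graph to be covered, but it stays fixed when we pass to subgraphs. Let
$$P=\big\lceil\max\{P_0,\ 1/a,\ 8/(1-\sigma),\ \ln D\}\big\rceil,$$
where $P_0$ is a sufficiently large absolute constant. In particular $\ln\lambda\ge1/P$.

Write $B(A,r)=\{x:\operatorname{dist}(x,A)\le r\}$, and define
$$\operatorname{vol}(x)=1+\frac{\deg x}{D},\qquad \operatorname{vol}(A)=\sum_{x\in A}\operatorname{vol}(x),\qquad \mu(A)=\sum_{x\in V}\operatorname{vol}(x)\,\lambda^{-\operatorname{dist}(x,A)}.$$
The set function $\mu$ is monotone, and $|A|\le\operatorname{vol}(A)\le\mu(A)$.

For an edge function $w\ge0$, put $w(x)=\sum_{y\sim x}w(xy)$ and $|w|_p=(\sum_ew(e)^p)^{1/p}$. An edge function $c$ *carries* $w$ if $c\ge w$ and
$$c(xy)\ge(1-\varepsilon)\,\frac{c(x)+w(x)}{\deg x}\quad\text{for all }x\text{ and all }y\sim x.\tag{2}$$
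If $c_i$ carries $w_i$ for each $i$, then $\sum c_i$ carries $\sum w_i$.

**Lemma 5.** If $w$ is supported on the edges of $G[A]$, it has a carrier $c$ with
$$\sum_x\big(c(x)+w(x)\big)\lambda^{\operatorname{dist}(x,A)}\le P\,D^{1-a}\,|w|_p\,\mu(A)^{1-a}.$$

*Proof.* Apply Lemma 4 to $g(x)=2w(x)/\deg x$. By Jensen's inequality, $\|g\|\le4|w|_p$. Set
$$c(xy)=(1-\varepsilon)\max\{u(x),u(y)\}+w(xy).$$
Then $c(x)+w(x)=\deg(x)u(x)$, which gives (2). The bound follows from Lemma 4 and $\deg x\le D\operatorname{vol}(x)$. ∎

## 3. Running jobs that may fail

A *tour from $o$* is an ε-steered walk started at $o$, together with an almost surely finite stopping time at which it is at $o$.

A *job* consists of a *site* $y\in V$, a subtree $\mathcal T$ of $G$ containing $y$, and a stopped ε-steered walk from $y$. This walk has finite expected length, visits only vertices of $\mathcal T$, and ends by declaring success or failure. On success it must be at $y$. Each run of a job uses fresh randomness.

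Fix a root $o$. Let $I$ be a finite family of jobs, with sites $y_i$, trees $\mathcal T_i$ and failure probabilities $f_i$. An edge function $w$ *serves* $I$ if:

1. each $y_i$ is joined to $o$ by a walk along which $\sum_e1/w(e)\le1$;
2. $w\ge\sum_{i\in I}f_i\mathbf 1_{E(\mathcal T_i)}$.

**Lemma 6.** Suppose that $w$ serves $I$ and $c$ carries $w$. Let $0<\delta\le1/8$, and suppose $f_i\le\delta$ for all $i\in I$. There is a tour from $o$, called a *round*, made up of runs of jobs and other, *ordinary*, steps, such that:

- the expected number of ordinary steps from $x$ is at most $c(x)+w(x)$;
- each job is run exactly $\delta$ times in expectation;
- each job succeeds at least once with probability at least $\delta(1-3\delta)$.

*Proof.* Let $\eta_i$ be the law of the final position of job $i$. For each $i$ and $x$, send flow $\delta\eta_i(x)$ from $x$ to $y_i$ along $\mathcal T_i$. Let $F(x,y)\ge0$ be the total sent along the directed edge $(x,y)$. A job ends away from its site only if it fails, so $F(x,y)\le w(xy)$.

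Define a Markov chain on $V\cup\{\dagger\}$ which chooses among the following moves in proportion to their weights:

- from $x$, an ordinary step to $y\sim x$, with weight $c(xy)+F(x,y)$;
- from $y_i$, a complete run of job $i$, with weight $\delta$;
- the moves $o\to\dagger$ and $\dagger\to o$, each with weight $1$.

The ordinary steps from $x$ have total weight at most $c(x)+w(x)$. By (2), an ordinary step therefore goes to each neighbour with probability at least $(1-\varepsilon)/\deg x$.

Job $i$ contributes weight $\delta\eta_i(x)$ from $y_i$ to $x$, and $F$ closes this into a directed cycle. All other weights are symmetric. Thus in-weight equals out-weight at every state. Consequently the out-weight $\nu$ is an invariant measure, and the states reachable from $\dagger$ form an irreducible class. This class contains all the sites, and we restrict to it.

A round is one excursion from $\dagger$, with its first and last moves deleted. Since $\nu(\dagger)=1$, an excursion visits $x$ an expected $\nu(x)$ times. So the expected number of uses of each move equals its weight. This proves the first two claims.

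For distinct states $x,y$, let $\operatorname{esc}(x,y)$ be the probability that the chain started at $x$ hits $y$ before returning to $x$. Put
$$\mathcal R(x,y)=\frac1{\nu(x)\operatorname{esc}(x,y)}.$$
In any finite irreducible chain, reversible or not, $\mathcal R(x,y)$ equals the expected commute time between $x$ and $y$ divided by the total mass of $\nu$ [1, Chapter 2]. Hence $\mathcal R$ satisfies the triangle inequality. Considering a single move gives $\mathcal R(x,y)\le1/w(xy)$ for neighbours, and $\mathcal R(o,\dagger)\le1$. Therefore $\mathcal R(y_i,\dagger)\le2$.

Starting from $y_i$, the expected number of visits to $y_i$ before hitting $\dagger$ is $\nu(y_i)\mathcal R(y_i,\dagger)$. So the expected number of runs of job $i$ in that time is at most $2\delta$.

Let $Y$ count the successes of job $i$ in a round. After a success the chain is at $y_i$, so $\mathbb E[Y\mid Y\ge1]\le1+2\delta$. Since $\mathbb EY=\delta(1-f_i)$,
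$$\mathbb P(Y\ge1)\ge\frac{\delta(1-\delta)}{1+2\delta}\ge\delta(1-3\delta).\qquad∎$$

## 4. Passing to a smaller scale

Set $r_0=P^4$ and $r_{j+1}=r_j^4$. Set $\kappa_0=1$ and $\kappa_j=r_j^{12P}$ for $j\ge1$. For $j\ge0$ put
$$R_j=10\kappa_jr_j^3,\qquad W_j=R_j^{8P},\qquad \delta_j=2^{-j-3}.$$
Note that $r_j\ge4^jP^4$. For $j\ge1$ we also have
$$e^{r_{j-1}/P}\ge W_j^9,\qquad W_j\ge\max\{D,\ 4P^{28},\ r_j,\ \kappa_{j-1}\}.\tag{3}$$
For the first inequality, write $r=r_{j-1}$. Then $\ln W_j\le416P^2\ln r$, whereas $r/\ln r\ge P^4/(4\ln P)$ and $P$ is large. The second is immediate from the definitions.

A *$j$-pair* is a pair $(A,S)$ with $\varnothing\ne S\subseteq A\subseteq V$ such that every vertex of $A$ is joined to $S$ by a path in $G[A]$ of length at most $R_j$.

**Lemma 7.** Let $(A,S)$ be a $j$-pair with $j\ge1$. Write
$$r=r_{j-1},\quad \kappa=\kappa_{j-1},\quad W=W_j,\quad A^+=B(A,r_j),\quad M=\mu(A^+),$$
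and write $\widehat C=B(C,2r+1)$ for any set $C$. There exist a $(j-1)$-pair $(A',S')$, a set $Z\subseteq A$ of *landmarks*, and a family $\mathcal C$ of disjoint *cells*, partitioned into *groups*, with the following properties.

**(a)** $A\subseteq A'\cup\bigcup\mathcal C$. The set $B(A',r)$ and the sets $\widehat C$, $C\in\mathcal C$, lie in $A^+$.

**(b)** $S'\subseteq S\cup Z$ and $|Z|\le2M/W$.

**(c)** For $C\in\mathcal C$, the graph $G[C]$ is connected with diameter at most $2r^3$, and $\operatorname{vol}(\widehat C)\le W$. Each vertex lies in at most $W$ of the sets $\widehat C$.

**(d)** There are at most $M/\kappa$ groups, each with at most $W^2$ cells. The union of each group is connected. It contains a vertex, its *site*, joined to $S\cup Z$ by a path in $G[A^+]$ of length at most $10r^3$.

**(e)** $\mu(B(A',r))+\sum_{C\in\mathcal C}\operatorname{vol}(\widehat C)\le(1+\delta_j)M$.

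*Proof.* **Large balls.** Call $x\in A$ *fat* if $\operatorname{vol}(B(x,3r^3))>W$. Let $N$ be a maximal set of fat vertices with pairwise distances greater than $6r^3$. Their balls of radius $3r^3$ are disjoint subsets of $A^+$, so $|N|\le M/W$. Put $S'=S\cup N$.

Call $z\in A$ a *centre* if $\operatorname{dist}(z,S')>6r^3$. By maximality, no centre is fat. It follows that
$$\text{each ball }B(x,\tfrac32r^3)\text{ contains at most }W\text{ centres},\tag{4}$$
since all these centres lie within distance $3r^3$ of any one of them.

**Cells.** Our indices are the centres and one extra symbol $*$. For each index $z$ let $\xi_z=\min\{\xi'_z,r^3\}$, where the $\xi'_z$ are independent exponential variables of mean $r^2$. Define scores
$$s_z(x)=\operatorname{dist}(x,z)-\xi_z\quad(z\ne*),\qquad s_*(x)=\operatorname{dist}(x,S')-6r^3-\xi_*.$$
If the least score at $x$ is at most $0$, place $x$ in the cell $C_z$ of the minimizing index, breaking ties by a fixed order. Discard empty cells.

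The cells cover $A$, and $S'\subseteq C_*$. One step from $x\in C_z$ along a geodesic to $z$ lowers $s_z$ by $1$ and every other score by at most $1$. So the whole geodesic lies in $C_z$, and it has length at most $r^3$. Likewise every vertex of $C_*$ is joined to $S'$ within $C_*$ by a path of length at most $7r^3$.

For each centre $z$ we have $\widehat C_z\subseteq B(z,\frac32r^3)$. Together with (4), this gives (c) for all cells other than $C_*$. Every cell lies in $B(A,7r^3)$, so its $(2r+1)$-neighbourhood lies in $A^+$.

**Groups.** Call two cells adjacent if an edge joins them. The resulting graph is connected, because every centre is joined to $S\subseteq C_*$ within $A$. Take a spanning tree rooted at $C_*$. By (c), each non-root cell has fewer than $W$ children.

While some non-root cell has at least $W$ remaining descendants, itself included, choose a deepest such cell. Detach it and its descendants as a group, and take its centre as the site. The group has between $W$ and $W^2$ cells. There are at most $|A|\le M$ non-root cells, so at most $M/W$ groups arise in this way. Let $Z$ consist of their sites together with $N$. This gives (b).

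Each subtree still hanging from the root has fewer than $W$ cells. If it has at least $\kappa$ cells, make it a group, and take as its site a vertex adjacent to $C_*$. Otherwise merge it with $C_*$. Let $A'$ be the union of $C_*$ and the merged cells, and let $\mathcal C$ consist of the cells in groups.

Every vertex of $A'$ is joined to $S'$ within $A'$ by a path of length at most
$$7r^3+(\kappa-1)(2r^3+1)\le R_{j-1}.$$
So $(A',S')$ is a $(j-1)$-pair. Every group has at least $\kappa$ cells, and (a) and (d) follow.

**Overlap.** Properties (a)–(d) hold for all values of the shifts. It suffices to prove (e) in expectation.

Fix $x$, and let $k(x)$ count the cells, including $C_*$ and the merged cells, that meet $B(x,2r+1)$. Scores are 1-Lipschitz. So if $C_z$ meets this ball, then $s_z(x)$ is within $h=4r+2$ of the least score at $x$.

Condition on all shifts other than $\xi_z$. There is a threshold $t$ such that $z$ is the unique minimizer at $x$ exactly when $\xi_z>t$. The cell $C_z$ can meet the ball only if $\xi_z\ge t-h$, and
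$$\mathbb P(\xi_z\ge t-h)\le e^{h/r^2}\,\mathbb P(\xi'_z>t)\le e^{h/r^2}\big(\mathbb P(\xi_z>t)+e^{-r}\big).$$
By (4), only a fixed set of at most $W+1$ indices can contribute to $k(x)$. At most one index is the unique minimizer. Summing, and using (3),
$$\mathbb E\,k(x)+\lambda^{-r}\le e^{h/r^2}\big(1+(W+1)e^{-r}\big)+\lambda^{-r}\le1+\frac5r\le1+\delta_j.$$

A vertex $x\in A^+$ contributes at most $\operatorname{vol}(x)(k(x)+\lambda^{-r})$ to the left side of (e). Indeed, either a cell contained in $A'$ is counted by $k(x)$, or $x$ is at distance more than $r$ from $B(A',r)$. By (a), a vertex outside $A^+$ contributes no more than it contributes to $M$. Summing over $x$ proves (e) in expectation. ∎

## 5. Proof of Theorem 1

Put $L=r_0^7=P^{28}$ and define
$$K_0=L,\qquad K_j=\frac{1+\delta_j}{1-3\delta_j}\,K_{j-1}+2^{-j}L.$$
For $j\ge1$ the fraction is at most $1+5\delta_j$, and $\sum_{j\ge1}\delta_j=1/8$. Thus $K_j\le2e^{5/8}L\le4L$ for all $j$.

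We prove a stronger statement, in which steps far from the target set are expensive. This is what bounds the failure probabilities at the next scale.

**Proposition 8.** Let $(A,\{o\})$ be a $J$-pair in any graph $G$, and let $A^+=B(A,r_J)$. Let a step from $x$ cost $\lambda^{\operatorname{dist}(x,A^+)}$. There is a tour from $o$ that visits every vertex of $A$ and has expected cost at most $K_JD^{1-a}\mu(A^+)$.

*Proof.* We use strong induction on $J$, for all graphs simultaneously. When $J=0$, the argument below does not use the induction hypothesis.

**Step 1: decomposition.** Start with $(A_J,S_J)=(A,\{o\})$. For $j=J,\dots,1$, apply Lemma 7 to $(A_j,S_j)$, obtaining $(A_{j-1},S_{j-1})$, landmarks $Z_j$ and cells $\mathcal C_j$. Put
$$A_j^+=B(A_j,r_j),\qquad M_j=\mu(A_j^+),\qquad U_j=\sum_{C\in\mathcal C_j}\operatorname{vol}(\widehat C).$$
Then $A_0^+\subseteq\dots\subseteq A_J^+=A^+$, so $M_0\le\dots\le M_J$. Also
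$$M_{j-1}+U_j\le(1+\delta_j)M_j.\tag{5}$$
It suffices to visit every vertex of $A_0$ and of all the cells.

For each $z\in Z_i$, fix a path in $G[A_i]$ from $z$ to $S_i$ of length at most $R_i$. Call it an *$i$-road*. By Lemma 7(b), $S_i\subseteq\{o\}\cup Z_{i+1}\cup\dots\cup Z_J$. So from any landmark we can reach $o$ by following roads of strictly increasing levels.

**Step 2: jobs.** We form batches of jobs numbered $0,\dots,J$. Batch $0$ has one job at each vertex of $A_0$. These jobs take no steps and always succeed.

For $j\ge1$, batch $j$ has one job for each group of $\mathcal C_j$. Write $r=r_{j-1}$ and $W=W_j$. Consider a cell $C\in\mathcal C_j$ and a vertex $v\in C$. In the graph $H=G[\widehat C]$, the pair $(B(C,1),\{v\})$ is a $(j-1)$-pair. By induction, there is a tour in $H$ from $v$ which visits all of $B(C,1)$ and has expected cost at most
$$K_{j-1}D^{1-a}\operatorname{vol}(\widehat C).\tag{6}$$
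Here we used that degrees in $H$ are at most those in $G$. In this cost every step counts at least $1$, and a step from a vertex at distance $2r+1$ from $C$ counts $\lambda^r$.

Vertices within distance $2r$ of $C$ have the same neighbours in $H$ and $G$. We can therefore run this tour in $G$, stopping with failure if it reaches distance $2r+1$ from $C$. Its expected length is at most (6). If it fails, the corresponding tour in $H$ pays at least $\lambda^r$. By (3), the failure probability is at most
$$4L\,D\,W\lambda^{-r}\le W^{-6}.$$

Now take a group, and choose a spanning tree of its cells rooted at the cell containing its site. Use the site as the starting vertex of the root cell. In each other cell, use a vertex adjacent to the parent cell.

Run the root cell's tour. Whenever a cell's tour first visits the starting vertex of one of its children, suspend it, process that child recursively, and then resume. Abort the whole job at the first failure. Each cell's tour is run at most once. A successful job visits the entire group and ends at the site.

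By the union bound, the job has failure probability at most $W^{-4}\le\delta_j$. As its tree, take a spanning tree of the graph induced by the union of its sets $\widehat C$. This tree has at most $W^3$ edges, and by Lemma 7(c) each edge belongs to at most $W$ trees of the batch. Hence any subfamily $I$ of the batch satisfies
$$\Big|\sum_{i\in I}f_i\mathbf 1_{E(\mathcal T_i)}\Big|_p\le W^{-3}\big(|I|W^3\big)^a\le|I|^a.\tag{7}$$
The bound $|I|^a$ also holds for batch $0$, where there are no failures.

All jobs stay in $A^+$, where steps cost $1$. By (6), the expected costs of the jobs in batch $j\ge1$, each run once, sum to at most
$$K_{j-1}D^{1-a}U_j.\tag{8}$$

**Step 3: weights.** Let batch $j$ have $N_j$ jobs. Then $N_j\le M_j$ for all $j$, and $N_j\le M_j/\kappa_{j-1}$ for $j\ge1$. Put $\ell_0=10r_0^3$, and $\ell_j=10r_{j-1}^3$ for $j\ge1$.

Each site in batch $j$ has a route to $o$ of the following form. It begins with an *access path* in $G[A_j^+]$ of length at most $\ell_j$. It then uses at most one $i$-road for each $i\ge\max\{j,1\}$.

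Let $I$ be a subfamily of the batch with $|I|=\phi N_j>0$. Define edge functions as follows.

- $w_{\rm loc}$ is $2\ell_j$ times the indicator of the union of the access paths of $I$, plus the function in (7).
- For $i\ge\max\{j,1\}$, $w_i$ is $2^{i+1}R_i$ times the indicator of the union of the $i$-roads used by $I$.

Their sum $w$ serves $I$, since along each route
$$\sum_e\frac1{w(e)}\le\frac12+\sum_{i\ge1}2^{-i-1}=1.$$

By (7), $|w_{\rm loc}|_p\le3\ell_j^2|I|^a$. For $j\ge2$ we have $\kappa_{j-1}^a\ge r_{j-1}^{12}$. It follows that
$$|w_{\rm loc}|_p\,M_j^{1-a}\le\beta_j\phi^{a/2}M_j,\qquad\text{where }\ \beta_j=\begin{cases}300r_0^6,&j\le1,\\ 1/r_j,&j\ge2.\end{cases}$$

The number of $i$-roads used is at most
$$\min\{\phi M_i,\ 2M_i/W_i\}\le M_i(2\phi/W_i)^{1/2}.$$
Since $W_i^{a/2}\ge R_i^4$, we obtain
$$|w_i|_p\,M_i^{1-a}\le2^{i+1}R_i^{1+a}(2\phi/W_i)^{a/2}M_i\le\phi^{a/2}M_i/r_i.$$

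Apply Lemma 5 to $w_{\rm loc}$ with the set $A_j^+$, and to each $w_i$ with the set $A_i^+$. These sets lie in $A^+$, so distances to them are at least the distances to $A^+$. Adding the carriers gives a carrier $c$ of $w$ with
$$\sum_x\big(c(x)+w(x)\big)\lambda^{\operatorname{dist}(x,A^+)}\le PD^{1-a}\phi^{a/2}\Big(\beta_jM_j+\sum_{i=j}^J\frac{M_i}{r_i}\Big).\tag{9}$$

**Step 4: the tour.** Process the nonempty batches one after another. For batch $j$, run rounds from Lemma 6 with $\delta=\delta_j$ until every job has succeeded. At the start of each round, let $I$ be the family of jobs that have not yet succeeded, and use the weights from Step 3.

A job takes part in at most $1/(\delta_j(1-3\delta_j))$ rounds in expectation. In each of them it is run an expected $\delta_j$ times. By (8), the total expected cost of the job runs in batch $j\ge1$ is at most
$$\frac{K_{j-1}D^{1-a}U_j}{1-3\delta_j}.\tag{10}$$

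Let $\phi_k$ be the fraction of the batch still pending after $k$ rounds. Then $\mathbb E\phi_k\le(1-\delta_j/2)^k$. By Jensen's inequality,
$$\sum_{k\ge0}\mathbb E\big[\phi_k^{a/2}\big]\le\frac1{1-(1-\delta_j/2)^{a/2}}\le\frac4{a\delta_j}\le2^{j+5}P.$$
By Lemma 6, (9) bounds the expected cost of the ordinary steps in one round. Summing over rounds and batches, the ordinary steps have expected total cost at most
$$D^{1-a}\sum_{i=0}^J32P^2\,2^i\Big(\beta_i+\frac2{r_i}\Big)M_i\le D^{1-a}\sum_{i=0}^J2^{-i}LM_i.\tag{11}$$
The last inequality holds because $4^i(\beta_i+2/r_i)\le1202\,r_0^6$, while $L=P^4r_0^6$ and $P$ is large.

**Step 5: summation.** By (10) and (11), the tour has expected cost at most $D^{1-a}\Sigma_J$, where
$$\Sigma_0=LM_0,\qquad \Sigma_j=\Sigma_{j-1}+\frac{K_{j-1}U_j}{1-3\delta_j}+2^{-j}LM_j.$$
If $\Sigma_{j-1}\le K_{j-1}M_{j-1}$, then (5) gives
$$\Sigma_j\le\frac{K_{j-1}(M_{j-1}+U_j)}{1-3\delta_j}+2^{-j}LM_j\le K_jM_j.$$
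Since $\Sigma_0=K_0M_0$, we conclude that $\Sigma_J\le K_JM_J$. ∎

*Proof of Theorem 1.* Take $D=d$ and $A=V$, let $o$ be any vertex, and choose $J$ with $R_J\ge n$. Every step costs $1$ and $\mu(V)=2n$. Proposition 8 gives
$$T(G,\varepsilon)\le8P^{28}\,n\,d^{1-a}.\tag{12}$$
Here $P=O_{\varepsilon,a}(1+\ln d)$. Applying (12) with $a$ replaced by a slightly larger number below $\alpha(\varepsilon)$ absorbs the logarithmic factor. This proves the first claim.

For the second claim take $a=\varepsilon$. Since $b^\varepsilon\le1-\varepsilon+\varepsilon b$, we have $\sigma\le1-\varepsilon^2$, and so $P=O(\varepsilon^{-2}+\ln d)$. Also $(\ln d)^{28}\le(28/\varepsilon)^{28}d^\varepsilon$. Hence (12) is $O(\varepsilon^{-56}nd)=O(\varepsilon^{-56}|E|)$. ∎

## 6. Sharpness of the exponent

We use a layered graph, as in [3], but with layers of equal size and growing degrees.

*Proof of Theorem 2.* Since $T(G,\varepsilon)\ge n-1$ always, we may assume that $\alpha(\varepsilon)<a<1$ and that $\Delta$ is large. By the definition of $\alpha$, there is $b>1$ with
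$$\theta:=\frac{(1-\varepsilon)b}{1+\varepsilon b}>b^{1-a}.$$
Put $d_i=\lceil b^i\rceil$. Let $k$ be the largest integer with $(k+1)d_k\le\Delta$, so that $\Delta=b^{k+o(k)}$. Let $N=\lfloor n/(k+1)\rfloor\ge d_k$.

Take layers $V_0,\dots,V_k$, each a copy of $\mathbb Z_N$. For $i<k$, join $x\in V_i$ to the vertices $x,x+1,\dots,x+d_i-1$ of $V_{i+1}$. Attach any leftover vertices as a pendant path at a vertex of $V_k$, and regard them as belonging to layer $k$. The graph has maximum degree at most $\Delta$. It is connected because $d_1\ge2$.

From layer $i$ with $0<i<k$, any ε-steered walk moves to layer $i+1$ with probability at least
$$q_i=\frac{(1-\varepsilon)d_i}{d_i+d_{i-1}},$$
and otherwise moves to layer $i-1$. Define $g_k=1$ and $g_i=(1+q_ig_{i+1})/(1-q_i)$ for $0<i<k$. Let $h$ equal $g_1+\dots+g_i$ on layer $i$, with $h=0$ on $V_0$.

Outside $V_0$, the conditional expected change of $h$ in one step is at least $-1$. By optional stopping, under any strategy the expected time to reach $V_0$ from $V_1$ is at least
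$$g_1\ge\prod_{i=1}^{k-1}\frac{q_i}{1-q_i}=\theta^{k+o(k)},$$
because $q_i/(1-q_i)\to\theta$.

To visit all of $V_0$, the walk must travel from $V_1$ to $V_0$ at least $N-1$ times. Hence, for large $\Delta$,
$$T(G,\varepsilon)\ge(N-1)g_1\ge n\,\theta^{k+o(k)}\ge n\Delta^{1-a}.\qquad∎$$

*Proof of the second part of Theorem 3.* Use the same graph with no leftover vertices, and identify all of $V_0$ to a single vertex $v$. The graph remains simple because $d_0=1$. We have
$$\pi(v)=\frac1{2\sum_{i<k}d_i}=b^{-k+o(k)}.$$
Under any strategy, the expected return time to $v$ is at least $g_1$. So every time-independent strategy has
$$\pi'(v)\le\theta^{-k+o(k)}=o\big(\pi(v)^{1-a}\big)\quad\text{as }k\to\infty.\qquad∎$$

## References

1. D. Aldous and J. A. Fill, *Reversible Markov Chains and Random Walks on Graphs*, unfinished monograph, 2002.
2. Y. Azar, A. Z. Broder, A. R. Karlin, N. Linial and S. Phillips, Biased random walks, *Combinatorica* 16 (1996); preliminary version in STOC 1992.
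3. B. Bukh and Q. Dubroff, Faster random walks via infrequent steering, arXiv:2605.18712.
4. A. Georgakopoulos, J. Haslegrave, T. Sauerwald and J. Sylvester, Choice and bias in random walks, ITCS 2020.
5. A. Georgakopoulos, J. Haslegrave, T. Sauerwald and J. Sylvester, The power of two choices for random walks, *Combin. Probab. Comput.* 31 (2022), 73–100.
6. J. Haslegrave, T. Sauerwald and J. Sylvester, Time dependent biased random walks, *ACM Trans. Algorithms* (2022); arXiv:2006.02475.
7. G. L. Miller, R. Peng and S. C. Xu, Parallel graph decompositions using random shifts, SPAA 2013; arXiv:1307.3692.
8. G. L. Miller, R. Peng, A. Vladu and S. C. Xu, Improved parallel algorithms for spanners and hopsets, SPAA 2015.
9. S. Olesker-Taylor, T. Sauerwald and J. Sylvester, Time-biased random walks and robustness of expanders, arXiv:2412.13109.
10. N. Tung and R. Ueltzen, On efficient graph covers and steered random walks, arXiv:2607.25016.
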